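\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\begin{frontmatter}
\title{On the non-uniqueness for the two-species\\ Vlasov--Poisson and Vlasov--Maxwell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the uniqueness problem for a collisionless plasma of two species in three dimensions, governed by the Vlasov--Poisson or the relativistic Vlasov--Maxwell equations without external force. First, we eliminate the distribution functions in Lagrangian coordinates and linearize around a neutral, freely streaming, self-similar state. Then a family of variational problems, in which the growth rate is frozen, yields a linearized solution that vanishes at the initial time and grows like a high power of $t$. Finally, we prove that for every $p<2$ and every $r<\infty$ there is a nonnegative, compactly supported datum in $L^p$ with a continuum of solutions whose densities are bounded in $L^r$. These solutions conserve energy and are transported by Lipschitz fields. Thus Loeper's uniqueness condition, boundedness of the densities, cannot be relaxed to any finite Lebesgue exponent for two species. Moreover, the densities are $O(t^{-2})$ in $L^\infty$, and we show that this rate is optimal for the Vlasov--Poisson equations.
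\end{abstract}
\end{frontmatter}

\section{Introduction}

When streams of charged particles pass through each other, a small separation of charge can be amplified at the expense of their kinetic energy. This is the two-stream instability. Its linear theory was developed by Buneman \cite{Bun} and Penrose \cite{Pen}, and a nonlinear version was proved by Guo and Strauss \cite{GS}. The growth rate is of the order of the square root of the density. If the density behaves like $t^{-2}$ as $t\downarrow0$, this rate is not integrable in time, and one may suspect that a disturbance can grow out of nothing.

In this paper we show that this does happen. A plasma whose two species have the same initial distribution carries no charge and no current, and it can stream freely for ever. We construct such a plasma which can also generate an electric field spontaneously. We begin by setting up the problem.

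\subsection{Formulation in Eulerian coordinates}

The species have charges $\pm1$, masses $m_\pm>0$ and distribution functions $f_\pm(t,x,u)\ge0$, where $x\in\R^3$ and $u\in\R^3$ is the momentum per unit mass. The velocity is $v=u/\sqrt{1+\iota|u|^2}$, with $\iota=0$ in the classical case and $\iota=1$ in the relativistic case. We consider
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\partial_tf_\pm+v\cdot\nabla_xf_\pm\pm m_\pm^{-1}E\cdot\nabla_uf_\pm=0,\\
&E=\nabla\Delta^{-1}(\rho_+-\rho_-),\qquad \rho_\pm=\int f_\pm\dd u .
\end{aligned}\right.
\end{equation}
For $\iota=0$ this is the Vlasov--Poisson system. In the Vlasov--Maxwell system, $E$ is replaced by $E+v\times B$ in the first line of \eqref{VP}, and the second line is replaced by
\begin{equation}\label{Max}
\partial_tE=\curl B-j,\quad \partial_tB=-\curl E,\quad \Div E=\rho_+-\rho_-,\quad \Div B=0,
\end{equation}
where $j=\int v(f_+-f_-)\dd u$. Our solutions of \eqref{VP} will be spherically symmetric and will solve the Vlasov--Maxwell system with $B=0$. We always take
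\begin{equation}\label{data}
f_+|_{t=0}=f_-|_{t=0}=f_0 ,
\end{equation}
so that $f_\pm=f_0(x-tv,u)$, $E=0$ is one solution.

\subsection{Formulation in Lagrangian coordinates}

The particle paths solve
\begin{equation}\label{char}
X''=\pm m_\pm^{-1}\Gamma(X')E(t,X),\qquad
\Gamma(v):=\frac{\partial v}{\partial u}=\sqrt{1-\iota|v|^2}\,(I-\iota v\otimes v).
\end{equation}
Put $J(v)=\det\Gamma(v)=(1-\iota|v|^2)^{5/2}$. Then $g_\pm=f_\pm/J$ is the density of particles with respect to $\mathrm dx\,\mathrm dv$. We write $g_0=f_0/J$. Since $f_\pm$ is constant along the paths,
\begin{equation}\label{lag}
g_\pm(t,x,v)=g_0(y,w)\,J(w)/J(v),
\end{equation}
where $(y,w)$ are the initial position and velocity of the path through $(x,v)$ at time $t$. The densities are therefore functionals $\rho_\pm[E]$ of the field, and $E$ is the only remaining unknown.

\subsection{Reformulation}

A vector field is called \emph{radial} if $E(Qx)=QE(x)$ for all $Q\in O(3)$. If $\varrho$ is a continuous radial function, the only continuous radial field with divergence $\varrho$ is
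\begin{equation}\label{Gauss}
\mathcal E[\varrho](x)=x\int_0^1\varrho(kx)k^2\dd k .
\end{equation}
Writing it as $e(|x|)x/|x|$, we have $e'=\varrho-2e/|x|$. Hence it is $C^1$, vanishes at the origin, and satisfies $\|\nabla\mathcal E[\varrho]\|_\infty\le C\|\varrho\|_\infty$. If $\varrho$ is supported in a ball centred at the origin and has zero integral, then $\mathcal E[\varrho]$ is supported in the same ball. In spherical symmetry, \eqref{VP} becomes
\begin{equation}\label{fix}
E=\mathcal T(E):=\mathcal E\big[\rho_+[E]-\rho_-[E]\big].
\end{equation}

Next we describe the data. Fix $\beta\ge2$. Let $\mathcal H$ be the set of nonnegative $h\in C_c^\infty(\R^6)$ which are invariant under $(x,v)\mapsto(Qx,Qv)$, $Q\in O(3)$, and supported in $\{1/2\le|x|\le3,\ |v|\le2\}$. For $h\in\mathcal H$ set
\begin{equation}\label{bunch}
h_\tau(x,v)=\tau^{1-3\beta}h\Big(\frac{x}{\tau^\beta},\frac{v}{\tau^{\beta-1}}\Big),\qquad
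g_0=\int_0^{\tau_0}h_\tau\frac{\mathrm d\tau}{\tau},\qquad \tau_0=\frac18 .
\end{equation}
We call $h_\tau$ the \emph{bunch} $\tau$. Its mass is $C\tau^{3\beta-2}$. We write $\rho^\tau_\pm$ for its densities when it moves in the field $E$, and $\bar\rho^\tau$ for its density under free streaming. Clearly
\begin{equation}\label{free}
\begin{gathered}
\bar\rho^\tau(t,x)=\int h_\tau(x-tv,v)\dd v\le\frac{C\tau}{(\tau+t)^3},\\
\bar\rho^\tau(t,x)=0\quad\text{if }|x|>3\tau^\beta+2t\tau^{\beta-1}.
\end{gathered}
\end{equation}
The scaling $(t,x,v)\mapsto(kt,k^\beta x,k^{\beta-1}v)$ sends the bunch $\tau$ to the bunch $k\tau$. It multiplies spatial densities by $k^{-2}$ and fields by $k^{\beta-2}$, and it preserves the equations when $\iota=0$.

\subsection{Linearization around the free-streaming state}

Let $q=m_+^{-1}+m_-^{-1}$. To first order in $E$, and for small velocities, a particle is displaced from its free path by $\pm m_\pm^{-1}\int_0^t(t-s)E\dd s$. The linearization of \eqref{fix} around the self-similar superposition of all bunches is therefore
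\begin{equation}\label{lin}
E=\cL E:=\int_0^\infty\cL^\tau E\,\frac{\mathrm d\tau}{\tau},
\end{equation}
where
\begin{equation}\label{Ltau}
\cL^\tau E(t,x)=-q\int\!\!\int_0^th_\tau(x-tv,v)\,(t-s)\,E\big(s,x-(t-s)v\big)\dd s\dd v .
\end{equation}
An integration by parts in $v$ gives
\begin{equation}\label{divL}
\Div\cL^\tau E=q\int\!\!\int_0^t(s\nabla_xh_\tau-\nabla_vh_\tau)(x-tv,v)\cdot E\big(s,x-(t-s)v\big)\dd s\dd v .
\end{equation}
By approximation, \eqref{divL} also holds for fields that are only bounded and continuous.

Let us recall what is known about existence and uniqueness. Most of the results are stated for one species. Global classical solutions of the Vlasov--Poisson system were obtained by Pfaffelmoser \cite{Pfa} and by Lions and Perthame \cite{LP}. Weak solutions of finite energy were constructed by Arsen'ev \cite{Ars} for bounded data, and by Horst and Hunze \cite{HH} for data in $L^1\cap L^p$ with $p\ge(12+3\sqrt5)/11\approx1.70$. For rougher data one has the renormalized solutions of DiPerna and Lions \cite{DL1}, whose Lagrangian structure was established by Ambrosio, Colombo and Figalli \cite{ACF}. For the Vlasov--Maxwell system, weak solutions exist for data in $L^1\cap L^2$ \cite{DL2}.

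Uniqueness is known only in much smaller classes. Loeper \cite{Loe} proved it for solutions of the Vlasov--Poisson system with bounded density, and his argument applies to each of several species. Miot \cite{Mio} allowed $\|\rho\|_{L^r}$ to grow linearly as $r\to\infty$, and further extensions are given in \cite{HM,CISS}. Like Yudovich's theorem for the Euler equations, these criteria do not reach any fixed finite $r$. On the negative side, Majda, Majda and Zheng \cite{MMZ} found non-unique weak solutions in one dimension, for data that are singular measures. To our knowledge, no example of non-uniqueness was known with integrable data and solutions transported by the flow of their own field.

In fluid mechanics, the passage from a self-similar instability to non-uniqueness is due to Jia and \v Sver\'ak \cite{JS} and Vishik \cite{Vis}. It was carried out for the forced Navier--Stokes equations in \cite{ABC} and, with computer assistance, for the unforced equations in \cite{HWY}. An analytic cascade construction is given in \cite{HQSZ}. We follow the self-similar strategy. No force is needed here, because every neutral free-streaming state is an exact solution.

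To find the instability we use a variational argument, which resembles the scheme by which Jiang, Jiang and Wang \cite{JJW} treated the magnetic Rayleigh--Taylor problem. They eliminate the transported quantity through the flow map. The resulting eigenvalue problem depends nonlinearly on the growth rate, so, following Guo and Tice \cite{GT}, they freeze that rate to recover a variational problem and match it afterwards. In our setting the distribution functions take the place of the frozen-in magnetic field. Self-adjoint families indexed by the growth rate were used for steady Vlasov equilibria by Lin \cite{Lin} and by Guo and Lin \cite{GL}. Our background is not steady, and the problem becomes self-adjoint only in the limit of sharply focused bunches.

Section 2 states the results. In Section 3 we construct a growing solution of \eqref{lin}. In Section 4 we estimate the particle paths and prove the linear result, Theorem \ref{thm1}. The non-uniqueness result, Theorem \ref{thm2}, is proved in Section 5.

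\section{Main results}

We first fix the function spaces. Let $\cC$ be the space of bounded, continuous, complex radial fields with the supremum norm. Given $R>0$, let $\cC_R$ be the subspace of fields supported in $\{|x|\le R\}$. Let $\cY$ consist of the fields in $\cC_R$ with continuous divergence, and put $\|\bE\|_{\cY}=\|\Div\bE\|_\infty$. By \eqref{Gauss}, this norm is equivalent to the $C^1$ norm.

For $T\in(0,1]$ and $b\ge2$, let $\cX_b$ be the space of fields
\begin{equation}\label{sim}
E(t,x)=t^{\beta-2}\,\bE(\log t,x/t^\beta),\qquad \bE\in C\big((-\infty,\log T];\cY\big),
\end{equation}
for which
\[
\|E\|_b:=\sup_{0<t\le T}t^{2-b}\|\Div E(t)\|_\infty=\sup_{\theta\le\log T}e^{-b\theta}\|\bE(\theta)\|_{\cY}<\infty .
\]
These fields are supported in the region $\mathcal K=\{(t,x):|x|\le Rt^\beta\}$.

Our first result concerns the linearized problem.

\begin{thm}\label{thm1}
Let $\beta\ge2$ and $a_0\ge3$. There are $h\in\mathcal H$, $R\ge8^\beta$, $z_*\in\mathbb C$ with $a:=\Rea z_*\ge a_0$, and $\bE_*\in\cY\setminus\{0\}$ such that
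\[
E_*(t,x)=t^{z_*+\beta-2}\,\bE_*(x/t^\beta)
\]
solves \eqref{lin}. Moreover, there is a linear operator $\mathcal S$, preserving real fields, such that $(I-\cL)\mathcal S=I$ on $\cX_b$ for every $b>a$. It is bounded on each of these spaces, uniformly in $T$.
\end{thm}

The idea of the proof is as follows. We let the bunch $\tau$ focus at time $\tau$ into a ball of radius $\varepsilon\tau^\beta$, which it crosses in a time of order $\varepsilon\tau$. On this short time scale the plasma near the origin looks like a steady system of beams arriving from all directions. For that system the eigenvalue problem is symmetric once the growth rate is frozen, and a test function exhibits a two-stream mode. The mode persists for small $\varepsilon$, with $z$ of order $1/\varepsilon$.

For the nonlinear problem we use the following notion of solution.

\begin{definition}
A \emph{Lipschitz Lagrangian solution} of \eqref{VP} on $[0,T]$ consists of a field $E\in C([0,T];C^1_b(\R^3))$ and of the functions $f_\pm$ obtained by transporting the initial data along \eqref{char}, such that the second line of \eqref{VP} holds.
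\end{definition}

The flow of such a solution consists of $C^1$ diffeomorphisms preserving $\mathrm dx\,\mathrm du$. Hence it is a distributional and a renormalized solution, and it preserves every integral $\int G(f_\pm)\dd x\dd u$.

\begin{thm}\label{thm2}
Let $\iota\in\{0,1\}$, $m_\pm>0$, $1\le p<2$, $1\le r<\infty$ and $N\ge1$. There are $T>0$, a nonnegative, compactly supported $f_0\in L^1\cap L^p(\R^6)$ which is smooth away from the origin, and Lipschitz Lagrangian solutions $(f^c_\pm,E^c)$, $c\in[0,1]$, of \eqref{VP}, \eqref{data} on $[0,T]$, with the following properties.
\begin{enumerate}
\item[(1)] $E^0=0$. If $c\ne c'$, then $E^c$ and $E^{c'}$ differ on every interval $(0,t)$.
\item[(2)] For $0<t\le T$,
\[
\|\rho^c_\pm(t)\|_{L^r}\le C,\qquad \|\rho^c_\pm(t)\|_{L^\infty}\le Ct^{-2},\qquad \|E^c(t)\|_{C^1}\le Ct^N .
\]
\item[(3)] Each solution is spherically symmetric, has compact support and conserves the total energy. Together with $B=0$ it solves the Vlasov--Maxwell system.
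\end{enumerate}
\end{thm}

The main difficulty in passing from Theorem \ref{thm1} to Theorem \ref{thm2} is that all the earlier bunches $\tau\ll t$ are still present near the origin. They are almost cold, so their response to the field loses a derivative, and we have no quadratic bound for the remainder. However, their density is small by dispersion. Interpolating between a dispersive bound and a quadratic bound for each bunch gives a superlinear remainder, which is enough.

The rate $t^{-2}$ in Theorem \ref{thm2} cannot be replaced by $t^{-\gamma}$ with $\gamma<2$, as the following variant of Loeper's argument shows.

\begin{pro}
Let $\iota=0$. Consider two Lipschitz Lagrangian solutions with the same nonnegative, compactly supported, integrable data. Let $n(t)$ be the largest of the four norms $\|\rho_{i,\pm}(t)\|_\infty$, $i=1,2$. If $\int_0^Tt\,n(t)\dd t<\infty$, then the solutions coincide.
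\end{pro}

\begin{proof}
Put $D(t)=\sum_\pm\|X_{1,\pm}(t)-X_{2,\pm}(t)\|_{L^2(f_\pm(0))}$. The fields are bounded, so $D(t)\le Ct^2$. Loeper's inequality \cite{Loe} states that
\[
\|\nabla\Delta^{-1}(\rho_1-\rho_2)\|_{L^2}\le\max_i\|\rho_i\|_\infty^{1/2}\,W_2(\rho_1,\rho_2)
\]
for nonnegative bounded densities of equal mass, where $W_2$ is the Wasserstein distance. Hence $\|E_1-E_2\|_{L^2}\le n^{1/2}D$. By \eqref{char},
\[
\frac{D(t)}t\le C\int_0^ts\big(\|\nabla E_1(s)\|_\infty+n(s)\big)\frac{D(s)}s\dd s ,
\]
and Gronwall's inequality gives $D=0$.
\end{proof}

\begin{rem}
The range $p<2$ overlaps the range of the existence theorem in \cite{HH}, and it reaches up to the exponent in \cite{DL2}. The theorem also shows that boundedness of the net charge $\rho_+-\rho_-$ does not imply uniqueness. The construction relies on the presence of two species. It does not decide the question for a single species, or for data in $L^p$ with $p\ge2$.
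\end{rem}

\section{Construction of a growing solution to the linearized equation}

We shall use the analytic Fredholm theorem in the following form \cite{Ste}. If $K(\lambda)$ is an analytic family of compact operators on a Banach space over a connected open set, and $I-K(\lambda)$ is invertible at one point, then it is invertible outside a discrete set.

\subsection{Growing mode ansatz and the fast variables}

Since $\cL$ commutes with the scaling, it maps the field $t^{z+\beta-2}\bE(x/t^\beta)$ to $t^{z+\beta-2}(L(z)\bE)(x/t^\beta)$. Here $L(z)=\int_0^\infty L^\tau(z)\dd\tau/\tau$ and
\begin{equation}\label{Lz}
L^\tau(z)\bE(x)=-q\int\!\!\int_0^1h_\tau(x-v,v)(1-s)s^{z+\beta-2}\,\bE\Big(\frac{x-(1-s)v}{s^\beta}\Big)\dd s\dd v .
\end{equation}
So we have to solve
\begin{equation}\label{eig}
\bE=L(z)\bE .
\end{equation}

Fix nonzero, nonnegative radial functions $\chi,\omega\in C_c^\infty(\R^3)$, supported in $\{|y|\le1\}$ and $\{1\le|v|\le2\}$, respectively. For $A>0$ and $0<\varepsilon\le1/2$ take
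\begin{equation}\label{heps}
h(x,v)=A\varepsilon^{-3}\chi\Big(\frac{x+v}\varepsilon\Big)\omega(v)\in\mathcal H .
\end{equation}
We substitute
\[
x=\varepsilon y,\quad s=1-\varepsilon\sigma,\quad \tau=1+\varepsilon\nu,\quad z=\lambda/\varepsilon,\quad e(y)=\bE(\varepsilon y).
\]
Then \eqref{eig} becomes $e=qAK_\varepsilon(\lambda)e$, where
\begin{align*}
K_\varepsilon(\lambda)e(y)&=-\int F_\varepsilon(y,v)\int_0^{1/\varepsilon}\sigma(1-\varepsilon\sigma)^{\frac\lambda\varepsilon+\beta-2}\,e\Big(\frac{y-\sigma v}{(1-\varepsilon\sigma)^\beta}\Big)\dd\sigma\dd v,\\
F_\varepsilon(y,v)&=\int_{-1/\varepsilon}^\infty\tau^{-3\beta}\chi\Big(\frac{y+\nu v}{\tau^\beta}\Big)\omega\Big(\frac v{\tau^{\beta-1}}\Big)\dd\nu .
\end{align*}
The formal limits as $\varepsilon\to0$ are
\begin{align*}
K_0(\lambda)e(y)&=-\int F_0(y,v)\int_0^\infty\sigma \exp(-\lambda\sigma)\,e(y-\sigma v)\dd\sigma\dd v,\\
F_0(y,v)&=\omega(v)\int_\R\chi(y+\nu v)\dd\nu .
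\end{align*}

\begin{lem}\label{lem:conv}
For $\Rea\lambda>0$, the operators $K_\varepsilon(\lambda)$, $0\le\varepsilon\le1/2$, are bounded on $\cC$ and analytic in $\lambda$. The operator $K_0(\lambda)$ is compact. As $\varepsilon\to0$, $K_\varepsilon(\lambda)\to K_0(\lambda)$ in operator norm, locally uniformly in $\lambda$.
\end{lem}

\begin{proof}
Putting $v=\tau^{\beta-1}w$, we find that the $v$-integral of the integrand defining $F_\varepsilon$ equals
\begin{equation}\label{tail}
\tau^{-3}\int\chi\Big(\frac y{\tau^\beta}+\frac{\nu w}\tau\Big)\omega(w)\dd w\le C\min\{\tau^{-3},|\nu|^{-3}\}.
\end{equation}
This includes the case $\varepsilon=0$, in which $\tau=1$. Since $\beta\ge2$, we also have
\[
\big|(1-\varepsilon\sigma)^{\lambda/\varepsilon+\beta-2}\big|\le\exp(-\sigma\Rea\lambda).
\]
These bounds give boundedness and analyticity. They also show that restricting the integrals to $|\nu|\le n$ and $1/n\le\sigma\le n$ changes the operator by a quantity whose norm tends to zero as $n\to\infty$. This is uniform in $\varepsilon$ and locally uniform in $\lambda$.

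Fix $n$ and let $\varepsilon<1/(2n)$. In the truncated operator, replace the variable $v$ by $y'=(y-\sigma v)/(1-\varepsilon\sigma)^\beta$. The result is an integral operator with a continuous kernel in $(y,y')$, supported in a compact set independent of $\varepsilon$. The kernel converges uniformly as $\varepsilon\to0$. So the truncated operators are compact and converge in norm, and the lemma follows.
\end{proof}

\subsection{Construction of a growing solution to the limit problem}

We now freeze a real $\lambda>0$ and maximize over real radial fields in $L^2(\R^3)$:
\begin{equation}\label{var}
\mu(\lambda)=\sup_{\|e\|_{L^2}=1}\langle K_0(\lambda)e,e\rangle .
\end{equation}

\begin{pro}\label{pro:var}
There is $\lambda_0>0$ with $\mu(\lambda_0)>0$. The supremum is then attained by a field $e_0\in\cC$, and $K_0(\lambda_0)e_0=\mu(\lambda_0)e_0$.
\end{pro}

\begin{proof}
(i) \emph{Symmetry and compactness.} The operator $K_0(\lambda)$ has the scalar kernel
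\[
k(y,y')=-\int_0^\infty F_0\Big(y,\frac{y-y'}\sigma\Big)\sigma^{-2}\exp(-\lambda\sigma)\dd\sigma .
\]
We have $F_0(y,v)=F_0(y-\sigma v,v)$ and $F_0(y,-v)=F_0(y,v)$, so $k$ is symmetric. Since $F_0$ is bounded and vanishes unless $1\le|v|\le2$,
\begin{equation}\label{ker}
|k(y,y')|\le C|y-y'|^{-1}\exp(-\lambda|y-y'|/2).
\end{equation}
Moreover, $\int|k(y,y')|\dd y'=\lambda^{-2}\int F_0(y,v)\dd v$. This tends to zero as $|y|\to\infty$, by \eqref{tail} and because only $|\nu|\ge(|y|-1)/2$ contributes.

By \eqref{ker}, $1_{\{|y|<n\}}K_0$ is a Hilbert--Schmidt operator. By Schur's test, $1_{\{|y|\ge n\}}K_0$ tends to zero in norm as $n\to\infty$. Thus $K_0(\lambda)$ is compact and self-adjoint on $L^2$, and a positive supremum in \eqref{var} is an eigenvalue. An eigenfunction is bounded, by \eqref{ker} and the Cauchy--Schwarz inequality. It is then continuous, by the truncation used in Lemma \ref{lem:conv}.

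(ii) \emph{A test function.} Let $\Psi\in C_c^\infty(\R)$ be even, real and nonzero, and let $\psi(y)=\Psi(|y|)$. For $D\ge1$ put $e_D(y)=(\nabla\psi)(y/D)$. We insert the definition of $F_0$ and parametrize the free paths as $y_0+D\sigma v$. This gives
\begin{multline*}
D^{-3}\langle K_0(D^{-2})e_D,e_D\rangle=-\iint\chi(y_0)\omega(v)\iint_{\sigma_1>\sigma_2}(\sigma_1-\sigma_2)\exp\Big(-\frac{\sigma_1-\sigma_2}D\Big)\\
\times\nabla\psi\Big(\frac{y_0}D+\sigma_1v\Big)\cdot\nabla\psi\Big(\frac{y_0}D+\sigma_2v\Big)\dd\sigma_1\dd\sigma_2\dd y_0\dd v .
\end{multline*}
All variables range over a compact set independent of $D$. We have $\nabla\psi(\sigma v)=\Psi'(\sigma|v|)v/|v|$, and two integrations by parts give
\[
\iint_{r_1>r_2}(r_1-r_2)\Psi'(r_1)\Psi'(r_2)\dd r_1\dd r_2=-\int_\R\Psi^2 .
\]
Consequently,
\[
\lim_{D\to\infty}D^{-3}\langle K_0(D^{-2})e_D,e_D\rangle=\int\chi\dd y\int\frac{\omega(v)}{|v|^3}\dd v\int_\R\Psi^2>0 .
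\]
It suffices to take $\lambda_0=D^{-2}$ with $D$ large.
\end{proof}

The frozen value $\lambda_0$ is a true growth rate of the limit problem when $qA\mu(\lambda_0)=1$. We use this condition to fix the amplitude $A$.

\subsection{Construction of a solution to \eqref{eig}}

\begin{pro}\label{pro:mode}
For every $a_0\ge3$ there are $h\in\mathcal H$, $z_1\in\mathbb C$ with $\Rea z_1\ge a_0$, and $\bE_1\in\cC\setminus\{0\}$ such that $\bE_1=L(z_1)\bE_1$.
\end{pro}

\begin{proof}
Put $P_\varepsilon(\lambda)=I-qAK_\varepsilon(\lambda)$. Since $\|K_0(\lambda)\|\le C\lambda^{-2}$ for real $\lambda>0$, the analytic Fredholm theorem applies to $P_0$. It provides $\delta\in(0,\lambda_0/2)$ such that $P_0$ is invertible on the circle $|\lambda-\lambda_0|=\delta$. By Lemma \ref{lem:conv}, $P_\varepsilon^{-1}$ exists on this circle and is uniformly bounded there for small $\varepsilon$.

Suppose that $P_\varepsilon$ were invertible in the whole disc along a sequence $\varepsilon\to0$. The maximum principle would then bound $P_\varepsilon(\lambda_0)^{-1}$ uniformly. This would give $\|e_0\|_\infty\le C\|P_\varepsilon(\lambda_0)e_0\|_\infty\to0$, which is false. So for every small $\varepsilon$ there is $\lambda_\varepsilon$ in the disc at which $P_\varepsilon$ is not invertible.

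The operator $qAK_\varepsilon(\lambda_\varepsilon)$ is the sum of a compact operator and an operator of norm less than one. Hence $P_\varepsilon(\lambda_\varepsilon)$ is Fredholm of index zero and has a nontrivial kernel. Take $h$ as in \eqref{heps} and $z_1=\lambda_\varepsilon/\varepsilon$, with $\varepsilon$ so small that $\lambda_0/(2\varepsilon)\ge a_0$.
\end{proof}

From now on $h$ is fixed, and constants may depend on it. The parameter $\varepsilon$ plays no further role.

\section{Instability for the linearized problem}

\subsection{Estimates along the particle paths}

Let $R\ge8^\beta$ and $\ell=(4R)^{1/\beta}\ge8$. Constants in this section may depend on $R$. Consider a real radial field $E$ on $(0,t]\times\R^3$ which is continuous together with $\nabla E$ and is supported in $\mathcal K$. Put
\[
M=M(t)=t^2\sup_{0<s\le t}\|\nabla E(s)\|_\infty .
\]
This quantity is invariant under the scaling. When $\iota=1$, we assume that $\ell t\le\tau_0$ and consider only bunches $\tau\le\tau_0$.

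\begin{lem}\label{lem:paths}
There is $M_0>0$ such that the following holds whenever $M\le M_0$.
\begin{enumerate}
\item[(1)] If $\tau>\ell t$ or $|x|>Rt^\beta$, then $\rho^\tau_\pm(t,x)=\bar\rho^\tau(t,x)$ and $\cL^\tau E(t,x)=0$.
\item[(2)] If $\tau\le\ell t$, then at time $t$
\begin{align}
\|\rho^\tau_\pm-\bar\rho^\tau\|_\infty+\|\Div\cL^\tau E\|_\infty&\le Ct^{-2}M\,\frac\tau t,\label{E1}\\
\|\rho^\tau_+-\rho^\tau_--\Div\cL^\tau E\|_\infty&\le Ct^{-2}M(M+\iota t^2)\Big(\frac t\tau\Big)^4.\label{E2}
\end{align}
\end{enumerate}
\end{lem}

\begin{proof}
(i) \emph{The paths.} Let $\tau\le\ell t$. We rescale the bunch $\tau$ to the bunch $1$. The final time becomes $S=t/\tau\ge1/\ell$, and $\iota$ becomes $\iota'=\iota\tau^{2\beta-2}$. We have $\iota'\le1/64$ and $\iota'\le C\iota t^2$. On $\{|v|\le4\}$, the functions $\Gamma-I$ and $J-1$ are $O(\iota')$ in $C^1$. Since $E(s,0)=0$,
\[
|\nabla E|\le MS^{-2},\qquad |E(s,x)|\le MS^{-2}|x| .
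\]

Take a path which, at time $0$ or at time $S$, has speed at most $3$ and position of modulus at most $4(\ell+1)S$. Let $X^0$ be the free path with the same position and velocity at that time. As long as $|X'|\le4$, we have $|X|\le CS$ and $|X''|\le CM/S$. For small $M_0$, a continuity argument gives $|X'|\le4$ on $[0,S]$, and
\begin{equation}\label{dev}
|X-X^0|\le CMS,\qquad |X'-(X^0)'|\le CM .
\end{equation}
In particular, the paths starting in $\operatorname{supp}h$ have speed at most $3$. In the variational equation of \eqref{char}, the coefficient of the position is $O(M/S^2)$ and that of the velocity is $O(M/S)$. Hence the path with initial values $|y|\le3$, $|w|\le3$ satisfies
\begin{equation}\label{jac}
\partial_wX(S;y,w)=S\big(I+O(M)\big).
\end{equation}

(ii) \emph{Proof of (1).} We use the original variables in this step. If $\tau>\ell t$, a free path from $\operatorname{supp}h_\tau$ satisfies
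\[
|X^0(s)|\ge\frac{\tau^\beta}2-2s\tau^{\beta-1}\ge\frac{\tau^\beta}4>Rs^\beta\qquad(s\le t).
\]
It never meets the field, so it is the true path. This proves (1) for $\tau>\ell t$.

It also shows that a path from $\operatorname{supp}h_\tau$ can satisfy $|X(s)|=Rs^\beta$ only if $\tau\le\ell s$. At such a time, step (i) gives
\[
|X'(s)|\le3\tau^{\beta-1}\le3\ell^{\beta-1}s^{\beta-1}=\frac{12R}\ell s^{\beta-1}<\beta Rs^{\beta-1}.
\]
Therefore a path which has entered $\mathcal K$ cannot leave it. This applies to the field $E$ and also to the zero field. So a true or free path which is outside $\mathcal K$ at time $t$ has always been outside, and it is both true and free. This proves (1).

(iii) \emph{The dispersive bound.} We return to the rescaled variables and use the change of variables of Bardos and Degond \cite{BD}. Fix $|y|\le3$, and let $\Xi(w)=(X(S;y,w)-y)/S$ for $|w|\le3$. By \eqref{dev} and \eqref{jac}, $\Xi$ is $O(M)$-close to the identity in $C^1$. Thus it is a diffeomorphism onto a set containing $\{|w|\le5/2\}$. It pushes $h(y,w)\dd w$ forward to a measure whose density is $h(y,\cdot)+O(M)$. Integrating in $y$, we obtain
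\[
\rho^1_\pm(S,x)=S^{-3}\int_{|y|\le3}\Big(h\Big(y,\frac{x-y}S\Big)+O(M)\Big)\dd y=\bar\rho^1(S,x)+O(MS^{-3}).
\]
Undoing the scaling multiplies densities by $\tau^{-2}$. This gives the bound for the first term in \eqref{E1}.

(iv) \emph{The quadratic bound.} Let $\kappa=\pm m_\pm^{-1}$. Consider the path through $(x,v)$ at time $S$, and let $X^0(s)=x-(S-s)v$. We may assume $|v|\le3$ and $|x|\le4(\ell+1)S$, since all the terms in the expansion of $g_\pm$ below vanish otherwise. By \eqref{dev},
\[
X''=\kappa E(s,X^0(s))+O\big(M(M+\iota')/S\big).
\]
The initial values of the path are therefore
\begin{align*}
y&=x-Sv+\kappa\int_0^SsE(s,X^0(s))\dd s+O\big(SM(M+\iota')\big),\\
w&=v-\kappa\int_0^SE(s,X^0(s))\dd s+O\big(M(M+\iota')\big).
\end{align*}
The two integrals are $O(MS)$ and $O(M)$, respectively, and $J(w)/J(v)=1+O(\iota'M)$. Taylor's formula in \eqref{lag}, with $h$ in place of $g_0$, yields
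\begin{multline*}
g_\pm(S,x,v)=h(x-Sv,v)+\kappa\int_0^S(s\nabla_xh-\nabla_vh)(x-Sv,v)\cdot E(s,X^0(s))\dd s\\
+O\big(S^2M(M+\iota')\big).
\end{multline*}
We integrate over $|v|\le3$, subtract the two species, use \eqref{divL} and undo the scaling. The result is \eqref{E2}.

Finally, take $\iota=0$ and apply \eqref{E2} and step (iii) to the field $\delta E$. Dividing by $\delta$ and letting $\delta\to0$ gives the bound for the second term in \eqref{E1}.
\end{proof}

By linearity, the assertions about $\cL^\tau$ hold for complex fields and without any smallness condition. Those in (1) involve only free paths, so they hold for every bounded continuous field supported in $\mathcal K$. Integrating \eqref{E1} against $\mathrm d\tau/\tau$, we see that $\cL$ is bounded on $\cX_b$ for every $b\ge2$, uniformly in $T$.

\subsection{Regularity of the growing mode}

We first choose $R$. Step (ii) above, applied to the zero field, shows that if $|x|>R$, then \eqref{Lz} involves only values of $\bE$ in $\{|x|>R\}$. Hence the mode of Proposition \ref{pro:mode} satisfies
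\[
\sup_{|x|>R}|\bE_1|\le q\Big(\sup_{|x|>R}\int_0^\infty\bar\rho^\tau(1,x)\frac{\mathrm d\tau}\tau\Big)\sup_{|x|>R}|\bE_1| .
\]
By \eqref{free}, the expression in parentheses tends to zero as $R\to\infty$. We fix $R\ge8^\beta$ so large that it is less than $1/q$. Then $\bE_1\in\cC_R$.

\begin{lem}\label{lem:L}
For $\Rea z>2$, the operator $L(z)$ is compact on $\cY$ and analytic in $z$, and
\begin{equation}\label{decay}
\|L(z)\|_{\cY\to\cY}\le C|z|^{-1/(\beta+3)} .
\end{equation}
Moreover, $\bE_1\in\cY$.
\end{lem}

\begin{proof}
On $\cC_R$, only the bunches $\tau\le\ell$ contribute to $L(z)$. By \eqref{free} and \eqref{E1},
\begin{equation}\label{old}
\|L^\tau(z)\|_{\cC_R\to\cC_R}+\|L^\tau(z)\|_{\cY\to\cY}\le C\tau .
\end{equation}
Write $L=L_{<\eta}+L_{>\eta}$ according to whether $\tau<\eta$ or $\tau>\eta$. The first part has norm $O(\eta)$ on both spaces. By \eqref{divL}, the second part is bounded from $\cC_R$ to $\cY$ and analytic in $z$. The embedding $\cY\subset\cC_R$ is compact, so letting $\eta\to0$ proves compactness and analyticity. For small $\eta$ we also get
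\[
\bE_1=(I-L_{<\eta}(z_1))^{-1}L_{>\eta}(z_1)\bE_1\in\cY .
\]

To prove \eqref{decay}, let $\bE\in\cY$ and $|v|\le2\ell^{\beta-1}$, and put
\[
P(s)=\bE\big(s^{-\beta}(x-(1-s)v)\big).
\]
Since $\bE$ is supported in $\{|x|\le R\}$, we have $|P'(s)|\le Cs^{-\beta}\|\bE\|_{\cY}$. An integration by parts gives
\[
\Big|\int_0^1s^{z+\beta-2+i}P(s)\dd s\Big|\le C|z|^{-1}\|\bE\|_{\cY}\qquad(i=0,1).
\]
Also $\int|\nabla h_\tau|(x-v,v)\dd v\le C\tau^{-2-\beta}$ for $\tau\le\ell$. Thus \eqref{divL} gives $\|L^\tau(z)\|_{\cY\to\cY}\le C\tau^{-2-\beta}|z|^{-1}$. We use this bound for $\tau>|z|^{-1/(\beta+3)}$ and \eqref{old} for smaller $\tau$. Integration against $\mathrm d\tau/\tau$ yields \eqref{decay}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

By Lemma \ref{lem:L} and the analytic Fredholm theorem, $I-L(z)$ fails to be invertible on $\cY$ at only finitely many points with $\Rea z\ge3$. One of them is $z_1$. Let $z_*$ be one with the largest real part $a$, and let $\bE_*\ne0$ belong to the kernel. This proves the first assertion.

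Fix an integer $n>\beta+3$. The function $m(z)=L(z)^n(I-L(z))^{-1}$ is analytic for $\Rea z>a$. By \eqref{decay}, it is $O(|z|^{-n/(\beta+3)})$ uniformly in every half-plane $\Rea z\ge b'>a$. Therefore
\[
Z(\theta)=\frac1{2\pi i}\int_{\Rea z=b'}e^{z\theta}m(z)\dd z
\]
does not depend on $b'>a$, and $\|Z(\theta)\|\le C_{b'}e^{b'\theta}$. Letting $b'\to\infty$ shows that $Z(\theta)=0$ for $\theta<0$.

In the variables \eqref{sim}, define
\[
\mathcal Z\bE(\theta)=\int_0^\infty Z(\theta')\bE(\theta-\theta')\dd\theta',\qquad
\mathcal S=I+\cL+\dots+\cL^{n-1}+\mathcal Z .
\]
The operator $\mathcal S$ is bounded on $\cX_b$ for every $b>a$, uniformly in $T$. It preserves real fields, because $m(\bar z)$ is the complex conjugate of $m(z)$.

On a function $e^{z\theta}\bE$ with $\bE\in\cY$ and $\Rea z>a$, the operators $\cL$ and $\mathcal Z$ act as $L(z)$ and $m(z)$. Hence $(I-\cL)\mathcal S=I$ on such functions. Let $a<b'<b$. By Fourier inversion on the line $\Rea z=b$, the restriction of any element of $C_c^\infty(\R;\cY)$ is an integral of such functions, and the integral converges in $\cX_{b'}$. Every element of $\cX_b$ is a limit in $\cX_{b'}$ of these restrictions. So the identity holds on $\cX_b$. \qed

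\section{Proof of Theorem \ref{thm2}}

Choose $\beta\ge2$ so large that
\begin{equation}\label{beta}
p<\frac{6\beta-3}{3\beta-1},\qquad r<\frac{3\beta}2 .
\end{equation}
Apply Theorem \ref{thm1} with $a_0=N+2$. Define $g_0$ by \eqref{bunch} and let $f_0=Jg_0$. We have
\[
\|h_\tau\|_{L^p}=C\tau^{1-3\beta+(6\beta-3)/p},
\]
and the exponent is positive by \eqref{beta}. Since $J$ is comparable to $1$ on the support of $g_0$, it follows that $f_0\in L^1\cap L^p$. The datum is nonnegative and compactly supported. It is smooth away from the origin, because the supports of the $h_\tau$ shrink to the origin as $\tau\to0$.

Multiplying $\bE_*$ by a constant, we may assume that $\Rea\bE_*\ne0$. Put $E_1=\Rea E_*\in\cX_a$, so that $E_1=\cL E_1$. We look for a solution of \eqref{fix} in the form $E=cE_1+G$, with $c\in[0,1]$ and $G$ in
\[
\mathcal B=\{G\in\cX_b:\ G\text{ is real},\ \|G\|_b\le1\},\qquad b=a+\tfrac15 .
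\]

\subsection{Estimate of the nonlinear remainder}

For such $E$ we have $M(t)\le Ct^a$. Take $T$ so small that $M(T)\le M_0$ and $\ell T\le\tau_0$. By Lemma \ref{lem:paths}(1), only the bunches $\tau\le\ell t$ contribute to $\mathcal T(E)$ and $\cL E$ at time $t$. In particular, the truncation at $\tau_0$ in \eqref{bunch} has no effect.

Each $\rho^\tau_+-\rho^\tau_-$ is continuous and radial, is supported in $\mathcal K$, and has zero integral. By \eqref{E1}, their integral against $\mathrm d\tau/\tau$ converges locally uniformly for $t>0$. Hence $\mathcal T(E)\in\cX_a$.

Put $\mathcal N(E)=\mathcal T(E)-\cL E$. Combining \eqref{E1} and \eqref{E2}, with $k=\tau/t$, we get
\begin{equation}\label{rem}
\begin{aligned}
t^2\|\Div\mathcal N(E)(t)\|_\infty&\le CM\int_0^\ell\min\big\{k,(M+t^2)k^{-4}\big\}\frac{\mathrm dk}k\\
&\le CM(M+t^2)^{1/5}\le Ct^{a+2/5}.
\end{aligned}
\end{equation}
Consequently, the map $\Phi(G)=\mathcal S\mathcal N(cE_1+G)$ satisfies $\|\Phi(G)\|_b\le CT^{1/5}$. For small $T$, independent of $c$, it maps $\mathcal B$ into itself.

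\subsection{Fixed-point argument}

Let $b'=a+\frac1{10}$. The set $\mathcal B$ is closed, bounded and convex in $\cX_{b'}$. We claim that $\{\mathcal N(cE_1+G):G\in\mathcal B\}$ is precompact in $\cX_{b'}$.

By \eqref{rem}, the times $t\le t_1$ contribute at most $Ct_1^{3/10}$ to the norm. On $[t_1,T]$, the bunches $\tau<\eta$ contribute at most $C(t_1)\eta$ to $\Div\mathcal N$, by \eqref{E1}. For $\tau\ge\eta$, the initial bunches are uniformly smooth. The flows in the variables $(x,u)$ are uniformly Lipschitz on bounded sets, since $\nabla E$ is uniformly bounded. Hence the densities $\rho^\tau_\pm$ are Lipschitz in $(t,x)$, with a constant depending on $\eta$ but not on $G$. By \eqref{divL}, the same is true of $\Div\cL^\tau E$.

Thus the functions $\Div\mathcal N(cE_1+G)$ are bounded and equicontinuous on $[t_1,T]\times\R^3$, and they are supported in a fixed compact set. The claim follows from the Arzel\`a--Ascoli theorem.

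If $G_n\to G$ in $\cX_{b'}$ with $G_n\in\mathcal B$, then the fields converge uniformly, and so do the particle paths. By \eqref{lag}, \eqref{divL}, \eqref{E1} and dominated convergence, $\Div\mathcal N(cE_1+G_n)$ converges pointwise to $\Div\mathcal N(cE_1+G)$. By precompactness, the convergence holds in $\cX_{b'}$.

Since $\mathcal S$ is bounded on $\cX_{b'}$, the map $\Phi:\mathcal B\to\mathcal B$ is continuous and has precompact range. Schauder's theorem gives a fixed point $G^c$. For $c=0$ we choose $G^0=0$. The field $E^c=cE_1+G^c$ satisfies
\[
(I-\cL)E^c=(I-\cL)G^c=\mathcal N(E^c),
\]
that is, $E^c=\mathcal T(E^c)$.

\subsection{Properties of the solutions}

We have $\|E^c(t)\|_{C^1}\le Ct^{a-2}\le Ct^N$. Setting $E^c(0)=0$, we obtain $E^c\in C([0,T];C^1_b)$. Define $f^c_\pm$ by transporting $f_0$. The field $E^c$ is radial and compactly supported, and its divergence is $\rho^c_+-\rho^c_-$. So it is the Coulomb field of this charge, and $(f^c_\pm,E^c)$ is a Lipschitz Lagrangian solution of \eqref{VP}, \eqref{data}. It is spherically symmetric and compactly supported.

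To prove (1), consider the times $t$ at which $t^{i\operatorname{Im}z_*}=1$. They accumulate at $0$, and at these times
\[
t^{2-a}\|\Div(E^c-E^{c'})(t)\|_\infty\ge|c-c'|\,\|\Rea\bE_*\|_{\cY}-2t^{1/5}.
\]
If $c\ne c'$, the right-hand side is positive for small $t$.

To prove (2), note that \eqref{free} and Lemma \ref{lem:paths} give $\rho^\tau_\pm\le C\tau(\tau+t)^{-3}$ for all $\tau\le\tau_0$. Integration against $\mathrm d\tau/\tau$ yields $\|\rho^c_\pm(t)\|_\infty\le Ct^{-2}$. Interpolating the bound $\rho^\tau_\pm\le C\tau^{-2}$ with the mass $C\tau^{3\beta-2}$, we also get
\[
\|\rho^\tau_\pm(t)\|_{L^r}\le C\tau^{-2+3\beta/r}.
\]
By \eqref{beta}, this is integrable against $\mathrm d\tau/\tau$ on $(0,\tau_0)$.

It remains to prove (3). The current $j$ is radial and bounded in $L^1$. By the continuity equation, $E^c(t)+\int_0^tj\dd s$ is an integrable radial field whose divergence vanishes in the sense of distributions on $\R^3$. Such a field is zero. Hence $\partial_tE^c=-j$. Since also $\curl E^c=0$, the equations \eqref{Max} hold with $B=0$.

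Let $e_\iota(u)$ be the kinetic energy per unit mass, so that $\nabla e_\iota=v$. Differentiating along the paths, we find
\[
\frac{\mathrm d}{\mathrm dt}\sum_\pm m_\pm\iint e_\iota f^c_\pm\dd x\dd u=\int E^c\cdot j\dd x=-\frac{\mathrm d}{\mathrm dt}\,\frac12\int|E^c|^2\dd x .
\]
So the total energy is constant on $[0,T]$. The proof of Theorem \ref{thm2} is complete. \qed

\end{document}
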